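\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}

\begin{document}

\title[Bounded generation and arithmeticity]{Bounded generation, arithmeticity, and big powers of M\"obius transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a boundedly generated discrete subgroup of $\SL_2(\R)\times\SL_2(\R)$ is either virtually solvable or, up to conjugation and commensurability, a Hilbert modular group. The same holds in $\SL_2(\R)\times\SL_2(\Q_p)$, with $\SL_2(\Z[1/p])$ in place of the Hilbert modular groups. We also determine which torsion-free subgroups of $\PGL_2$ over a field of characteristic zero have the big powers property. Both results come from a lower bound for the height of a product of large powers of M\"obius transformations, in which semi-simple and unipotent factors may be mixed freely. The proof combines a ping-pong argument at one place with Evertse's inequality for sums of $S$-units.
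\end{abstract}

\maketitle

\section{Statement of Main Results}

This note concerns the question of whether bounded generation forces a linear group to be arithmetic.

Recall that a group $\Gamma$ has {\bf bounded generation} (BG) if
$$\Gamma=\langle\gamma_1\rangle\cdots\langle\gamma_r\rangle$$
for some $\gamma_1,\dots,\gamma_r\in\Gamma$. This property passes to quotients and is invariant under commensurability. It holds for many $S$-arithmetic groups, among them $\SL_2(\cO)$ for every ring $\cO$ of $S$-integers in a number field with infinitely many units \cite{MRS}. The converse problem is open: {\it must a finitely generated Zariski-dense subgroup of a semi-simple group be $S$-arithmetic if it has} (BG)? See \cite{PS} for the general structure theory of groups with (BG).

For discrete subgroups of rank one Lie groups, bounded cohomology rules out (BG) outside the elementary cases \cite{Fu}. In higher rank the closest results are Diophantine. Corvaja, Rapinchuk, Ren and Zannier \cite{CRRZ} showed that if a linear group in characteristic zero is not virtually solvable, then at least two of the $\gamma_i$ must be non-semi-simple. Together with Demeio \cite{CDRRZ}, they used Evertse's inequality to bound from below the heights of products of powers of semi-simple matrices. These results give no information when there are many unipotent factors, as there are in the arithmetic examples.

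We allow arbitrary factors, and solve the problem for all discrete subgroups of the smallest groups of higher rank.

\begin{theo}[First Main Theorem: arithmeticity]\label{first}
Let $k=\R$ or $k=\Q_p$, and let $\Gamma$ be a discrete subgroup of $\SL_2(\R)\times\SL_2(k)$ which is not virtually solvable. The following are equivalent.
\begin{enumerate}
\item $\Gamma$ has {\rm (BG)}.
\item A conjugate of $\Gamma$ under $\GL_2(\R)\times\GL_2(k)$ is commensurable with $\SL_2(\cO)$. Here $\cO$ is the ring of integers of a real quadratic field if $k=\R$, and $\cO=\Z[1/p]$ if $k=\Q_p$, embedded in $\R\times k$ in the usual way.
\end{enumerate}
\end{theo}

Nothing is assumed about the covolume of $\Gamma$ or the algebraicity of its entries. The theorem therefore answers, for groups with (BG) in these products, the question of whether an irreducible discrete subgroup of a product must be a lattice (cf.\ \cite{BFML}). For subgroups of arithmetic groups we obtain the following.

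\begin{coro}\label{thin}
Let $\cO$ be the ring of integers of a real quadratic field, or of a cubic field which is not totally real. A subgroup of $\SL_2(\cO)$ with {\rm (BG)} is either virtually solvable or of finite index.
\end{coro}

Both statements rest on a result which requires no discreteness.

\begin{theo}\label{unip}
Let $\Gamma$ be a group with {\rm (BG)} which is not virtually solvable, and let $\rho_1,\dots,\rho_s\colon\Gamma\to\PGL_2(\C)$ be injective homomorphisms. Then $\Gamma$ has a subgroup $U$ such that every $\rho_j(U)$ consists of unipotent elements and $\rho_1(U)$ is not discrete.
\end{theo}

\begin{rema}
We do not solve the arithmeticity problem in general. In $\SL_2(\R)^3$, for instance, the subgroup $U$ given by Theorem \ref{unip} need not be a lattice in a maximal unipotent subgroup, and our argument stops there.
\end{rema}

The key statement is a height inequality. Call two elements of infinite order in $\PGL_2$, over a field of characteristic zero, {\bf transverse} if they have no common fixed point on the projective line over the algebraic closure. This happens exactly when the group they generate is not virtually solvable (see \S 2), so transversality in a group does not depend on its embedding in $\PGL_2$. Two non-trivial torsion-free abelian subgroups are called transverse if their non-trivial elements are.

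Let $K\subset\C$ be a number field, and let $h$ denote the absolute logarithmic Weil height on $K$ and on $\PGL_2(K)\subset\mathbb{P}^3(K)$. Fix a group $\Gamma$ which is not virtually solvable, together with injective homomorphisms $\rho_1,\dots,\rho_s\colon\Gamma\to\PGL_2(K)$. Put
$$h_\Gamma(\gamma)=\max_j h(\rho_j(\gamma)).$$

\begin{defi}
A {\bf chain} is a finite sequence $A_1,\dots,A_l$ of non-trivial finitely generated torsion-free abelian subgroups of $\Gamma$ such that
\begin{enumerate}
\item[(a)] $A_i$ and $A_{i+1}$ are transverse for $1\le i<l$;
\item[(b)] if $\rho_j(A_i)$ is unipotent for every $j$, then $\rho_1(A_i)$ is discrete in $\PGL_2(\C)$.
\end{enumerate}
\end{defi}

\begin{theo}[Height inequality for chains]\label{height}
For every chain $A_1,\dots,A_l$ with $l\ge1$, there are $c>0$ and finite sets $F_i\subset A_i$ such that
$$h_\Gamma(a_1\cdots a_l)\ \ge\ c\cdot\max_i h_\Gamma(a_i)\qquad\text{whenever } a_i\in A_i\setminus F_i\text{ for all }i.$$
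\end{theo}

Condition (b) is automatic for cyclic groups. After a specialization, this gives a statement valid over any field of characteristic zero.

\begin{theo}[Second Main Theorem: big powers]\label{second}
Let $F$ be a field of characteristic zero. Let $g_1,\dots,g_l\in\PGL_2(F)$ have infinite order, with $g_i$ and $g_{i+1}$ transverse for $1\le i<l$. Then there is $N$ such that
$$g_1^{n_1}\cdots g_l^{n_l}\ne1\qquad\text{whenever } |n_1|,\dots,|n_l|\ge N.$$
\end{theo}

A group has the {\bf big powers property} if, for any non-trivial elements $u_1,\dots,u_l$ with $[u_i,u_{i+1}]\neq1$ for $i<l$, one has $u_1^{n_1}\cdots u_l^{n_l}\ne1$ as soon as all the $n_i$ are large. This was proved for free groups by G.~Baumslag \cite{Ba}, for torsion-free hyperbolic groups by Olshanskii \cite{Ol}, and in the relatively hyperbolic setting by Kharlampovich and Myasnikov \cite{KM}. It is the main tool for showing that a group discriminates its extensions of centralizers \cite{BMR}. Those proofs use negative curvature, whereas the next result also applies to dense subgroups of compact groups and to lattices of higher rank.

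\begin{coro}\label{BP}
Let $F$ be a field of characteristic zero. A torsion-free subgroup of $\PGL_2(F)$ has the big powers property if and only if all its solvable subgroups are abelian. In particular, the property holds for every torsion-free subgroup of $\mathrm{SO}(3)$, and for every torsion-free irreducible cocompact lattice in $\mathrm{PSL}_2(\R)^a\times\mathrm{PSL}_2(\C)^b$.
\end{coro}

\section{Proofs}

We use some elementary facts about $\PGL_2$ over an algebraically closed field of characteristic zero.

An element $a$ of infinite order is conjugate either to $z\mapsto\lambda z$, with $\lambda$ not a root of unity, or to $z\mapsto z+1$. Its centralizer consists of the identity and the elements having the same fixed set as $a$. In particular, all non-trivial elements of a torsion-free abelian subgroup have the same fixed set.

A virtually solvable subgroup has a subgroup of finite index which fixes a point, and a point stabilizer is metabelian. Hence two elements of infinite order have a common fixed point if and only if they generate a virtually solvable group.

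Finally, a subgroup which is not virtually solvable is Zariski-dense, so it can move any finite subset of $\mathbb{P}^1$ off itself. In such a subgroup, every element of infinite order is transverse to one of its conjugates.

\subsection{A consequence of Evertse's inequality}
We normalize the absolute values $\|\cdot\|_w$ of $K$ so that the product formula holds and $h(x)=\sum_w\log\max(1,\|x\|_w)$. For a matrix $X$, we write $\|X\|_w$ for the largest absolute value of an entry.

As in \cite{CDRRZ}, the Diophantine input is Evertse's inequality, a consequence of the Subspace Theorem. We need its form at a single place \cite[Theorem 2]{Ev}.

\begin{theo}[Evertse]\label{evertse}
Let $S$ be a finite set of places of $K$ containing the archimedean ones, and let $v\in S$, $q\ge1$ and $\varepsilon>0$. There is $C>0$ such that, for all algebraic integers $x_1,\dots,x_q\in K$ with no vanishing non-empty subsum,
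$$\Big(\prod_{t=1}^q\prod_{w\in S}\|x_t\|_w\Big)\cdot\|x_1+\cdots+x_q\|_v\ \ge\ C\cdot\max_t\|x_t\|_v\cdot Y^{-\varepsilon},$$
where $Y$ is the largest modulus of a conjugate of one of the $x_t$.
\end{theo}

Below we work with sequences and suppress their index. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this index.

\begin{lemma}\label{small}
Let $\Lambda\subset K^\times$ be a finitely generated group, $v$ a place of $K$, and $H\to\infty$ a sequence of real numbers. Consider a sequence of non-zero sums $z=c_1\lambda_1+\cdots+c_q\lambda_q$, with $q$ fixed, $c_t\in K$ and $\lambda_t\in\Lambda$. Suppose that
$$h(c_t)=o(H),\qquad h(\lambda_t)=O(H),\qquad \log\|\lambda_t\|_v=o(H).$$
Then $\|z\|_v\ge e^{-o(H)}$.
\end{lemma}

\begin{proof}
Delete a maximal vanishing subsum from each sum. There are only finitely many patterns of deletion, so we may assume that no subsum vanishes. Choose $S\ni v$, consisting of the archimedean places and all places above finitely many primes, such that $\Lambda$ consists of $S$-units.

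There are positive integers $d$ and $u$, with $u$ an $S$-unit, such that all $dc_t$ and $u\lambda_t$ are algebraic integers, $\log d=o(H)$ and $\log u=O(H)$. Put $x_t=ud\,c_t\lambda_t$. Then
$$\prod_{w\in S}\|x_t\|_w=\prod_{w\in S}\|dc_t\|_w\le e^{h(dc_t)}=e^{o(H)},$$
and $\log Y\le C'H$ for a constant $C'$. Apply Theorem \ref{evertse} and divide by $\|ud\|_v$ to get
$$\|z\|_v\ge C\,e^{-\varepsilon C'H-o(H)}\,\|c_1\lambda_1\|_v.$$
Since $\|c_1\|_v\ge e^{-h(c_1)}$ and $\varepsilon$ is arbitrary, the lemma follows.
\end{proof}

\subsection{The height inequality}
Any chain can be extended at both ends, using transverse conjugates of its first and last terms. So Theorem \ref{height} follows from the next proposition. Part (i) is the statement that carries the induction.

\begin{prop}\label{main}
Let $A_0,A_1,\dots,A_{l+1}$ be a chain, with $l\ge0$. There are $c>0$ and finite sets $F_i\subset A_i$ such that every product $g=a_1\cdots a_l$ with $a_i\in A_i\setminus F_i$ satisfies:
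\begin{enumerate}
\item[(i)] $A_0$ and $gA_{l+1}g^{-1}$ are transverse;
\item[(ii)] if $l\ge 1$, then $h_\Gamma(g)\ge c\cdot\max_i h_\Gamma(a_i)$.
\end{enumerate}
\end{prop}

\begin{proof}
We use induction on $l$. The case $l=0$ is condition (a), so let $l\ge1$.

\smallskip
\noindent{\it Step 1: coordinates.} Enlarge $K$ so that the fixed points of all the $\rho_j(A_i)$ are $K$-rational. Fix a basis of each $A_i$, and let $|a|$ be the maximum norm of $a\in A_i$ in this basis. Each $\rho_j(A_i)$ is of one of two types.

In the {\it semi-simple type}, $\rho_j(a)$ is represented by $P+\lambda(a)Q$. Here $P,Q$ are fixed complementary idempotents of rank one, and $\lambda\colon A_i\to K^\times$ is an injective homomorphism. The logarithmic embedding of a group of $S$-units has finite kernel and discrete image. So, as $|a|\to\infty$,
\begin{equation}\label{ss}
h(\rho_j(a))=h(\lambda(a))+O(1)\asymp|a|.
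\end{equation}

In the {\it unipotent type}, $\rho_j(a)$ is represented by $I+m(a)N$. Here $N\ne0$ is a fixed nilpotent matrix, and $m\colon A_i\to K$ is an injective additive homomorphism. Then
\begin{equation}\label{un}
h(\rho_j(a))=h(m(a))+O(1)\le\log|a|+O(1).
\end{equation}

Call $i$ {\it cuspidal} if $\rho_j(A_i)$ is of unipotent type for every $j$. For cuspidal $i$ and $j=1$, condition (b) says that $m(A_i)$ is discrete in $\C$. The complex modulus of $m(a)$ is therefore $\asymp|a|$.

Suppose that the proposition fails. Then there is a sequence of tuples $(a_1,\dots,a_l)$, with $|a_i|\to\infty$ for every $i$, along which either (i) always fails or $h_\Gamma(g)=o(\max_i h_\Gamma(a_i))$. We may pass to subsequences freely. For $1\le i\le l$ put
$$H_i=\begin{cases}\log|a_i|&\text{if $i$ is cuspidal},\\ |a_i|&\text{otherwise},\end{cases}\qquad\qquad H=\max_iH_i.$$
Then $H\to\infty$, and $h_\Gamma(a_i)=O(H)$ by \eqref{ss} and \eqref{un}. We may assume that each ratio $H_i/H$ converges.

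\smallskip
\noindent{\it Step 2: choice of a representation and a place.} If $\lim H_i/H>0$ for some cuspidal $i$, take $j=1$ and let $v$ be the place given by $K\subset\C$.

Otherwise $\lim H_i/H=1$ for some non-cuspidal $i$. Choose $j$ such that $\rho_j(A_i)$ is of semi-simple type. The group $\lambda(A_i)$ consists of units outside finitely many places. By \eqref{ss}, there is a place $v$ such that $\log\|\lambda(a_i)\|_v\gg H$ along a subsequence.

From now on $j$ and $v$ are fixed, and types and fixed points refer to $\rho_j$. We may assume that $H^{-1}\log\|\lambda(a_i)\|_v$ converges for each $i$ of semi-simple type. Call $i\in\{1,\dots,l\}$ {\it dominant} in either of the following cases:
\begin{itemize}
\item $i$ is of semi-simple type and this limit is non-zero;
\item $i$ is cuspidal and $\lim H_i/H>0$.
\end{itemize}
By the choice of $j$ and $v$, there is at least one dominant index. The second case occurs only if $j=1$ and $v$ is the given archimedean place.

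If $i$ is dominant, then $\rho_j(a_i)$ is represented by a matrix
\begin{equation}\label{dom}
X_i=P_i+\epsilon_iQ_i,\qquad \|\epsilon_i\|_v\le e^{-\delta H},
\end{equation}
where $\delta>0$, $P_i$ and $Q_i$ are constant along the sequence. Indeed, we take $P+\lambda Q$, $Q+\lambda^{-1}P$ or $N+m^{-1}I$, as appropriate. In each case $P_i$ has rank one, and its kernel and image are fixed points of $A_i$. Write $\langle x,y\rangle=\det(x,y)$ for $x,y\in K^2$. Then
$$P_i\,y=\langle\eta_i,y\rangle\,\xi_i,$$
where $\xi_i,\eta_i$ are constant non-zero vectors representing fixed points of $A_i$.

If $i$ is not dominant, then $\rho_j(a_i)$ is represented by a matrix of one of the forms
\begin{equation}\label{nondom}
\begin{array}{ll}
X_i=P+\lambda(a_i)Q, & \text{with }\log\|\lambda(a_i)\|_v=o(H),\\[1mm]
X_i=I+m(a_i)N, & \text{with } h(m(a_i))=o(H).
\end{array}
\end{equation}
The last estimate follows from \eqref{un}. For cuspidal $i$ we have $\log|a_i|=o(H)$, and for non-cuspidal $i$ we have $\log|a_i|\le\log H$. In both lines of \eqref{nondom}, $\|X_i\|_v\le e^{o(H)}$.

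\smallskip
\noindent{\it Step 3: the blocks between dominant indices.} Let $i_1<\dots<i_r$ be the dominant indices, and put $i_0=0$ and $i_{r+1}=l+1$. Let $\eta_0$ and $\xi_{l+1}$ represent arbitrary fixed points of $A_0$ and $A_{l+1}$ respectively. For $0\le t\le r$ define
$$B_t=\prod_{i_t<i<i_{t+1}}X_i,\qquad z_t=\langle\eta_{i_t},B_t\,\xi_{i_{t+1}}\rangle,$$
with the product taken in increasing order of $i$.

Since $r\ge1$, each $B_t$ has fewer than $l$ factors. So part (i) of the induction hypothesis applies to the chain $A_{i_t},\dots,A_{i_{t+1}}$. It shows that $z_t\ne0$ for all but finitely many terms of the sequence.

Expand $z_t$ by means of \eqref{nondom}. We obtain a fixed number of terms $c\lambda$, where $c$ is a constant times a product of some of the $m(a_i)$, and $\lambda$ is a product of some of the $\lambda(a_i)$. These terms satisfy the hypotheses of Lemma \ref{small}. Therefore
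\begin{equation}\label{block}
\|z_t\|_v\ge e^{-o(H)}\qquad(0\le t\le r).
\end{equation}

\smallskip
\noindent{\it Step 4: conclusion.} The element $\rho_j(g)$ is represented by
$$X=B_0X_{i_1}B_1\cdots X_{i_r}B_r.$$
Substituting \eqref{dom} gives
$$\langle\eta_0,X\xi_{l+1}\rangle=z_0z_1\cdots z_r+E,\qquad \|E\|_v\le e^{-\delta H+o(H)},$$
because every term of $E$ contains some $\epsilon_i$. By \eqref{block},
\begin{equation}\label{coef}
\|\langle\eta_0,X\xi_{l+1}\rangle\|_v\ge e^{-o(H)}.
\end{equation}
In particular this coefficient is eventually non-zero, for each of the at most four choices of the pair of fixed points. Thus (i) eventually holds.

Moreover, \eqref{coef} gives $\|X\|_v\ge e^{-o(H)}$. Since $r\ge1$ and $\det P_{i_1}=0$, we also have $\|\det X\|_v\le e^{-\delta H+o(H)}$. By the product formula,
$$2h(\rho_j(g))=\sum_w\log\frac{\|X\|_w^2}{\|\det X\|_w}\ \ge\ \log\frac{\|X\|_v^2}{\|\det X\|_v}-\log2\ \ge\ \delta H-o(H).$$
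Hence $h_\Gamma(g)\gg\max_ih_\Gamma(a_i)$ along our subsequence. Together with (i), this contradicts the choice of the sequence.
\end{proof}

\begin{rema}[effectiveness]
The constant in Theorem \ref{evertse} is ineffective. So the proof does not bound the sets $F_i$, or the integer $N$ in Theorem \ref{second}.
\end{rema}

\subsection{Bounded generation}
We first reduce to number fields. For this we use the theorem of Ab\'ert, Lubotzky and Pyber \cite{ALP} that {\it a linear group with {\rm (BG)} over a field of positive characteristic is virtually abelian}.

\begin{lemma}\label{alg}
A subgroup of $\PGL_2(\C)$ which has {\rm (BG)} and is not virtually solvable is conjugate to a subgroup of $\PGL_2(K)$ for some number field $K\subset\C$.
\end{lemma}

\begin{proof}
The preimage $\Delta\subset\SL_2(\C)$ also has (BG). Suppose that some $\gamma\in\Delta$ has transcendental trace $\tau$. Choose a conjugate $\gamma'$ of $\gamma$ in $\Delta$ having no eigenvector in common with $\gamma$. This condition means that $\mathrm{tr}\,[\gamma,\gamma']\ne2$.

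Let $R$ be the ring generated by $(\mathrm{tr}\,[\gamma,\gamma']-2)^{-1}$ and the entries of the elements of $\Delta$. It is a finitely generated domain containing the polynomial ring $\Z[\tau]$. So there is $0\neq f\in\Z[\tau]$ such that every homomorphism from $\Z[\tau]$ to an algebraically closed field which does not kill $f$ extends to $R$. For a large prime $p$, we obtain a homomorphism $R\to\overline{\mathbb{F}_p(\tau)}$ sending $\tau$ to $\tau$.

The images of $\gamma$ and $\gamma'$ have transcendental eigenvalues and no common eigenvector. Hence no non-trivial powers of them commute. The image of $\Delta$ thus has (BG) but is not virtually abelian, contrary to \cite{ALP}.

All traces in $\Delta$ are therefore algebraic. Since $\Delta$ is irreducible, it is conjugate into $\SL_2(\overline{\Q})$. Finite generation completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unip}]
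Suppose, on the contrary, that

\smallskip
$(*)$ \ $\rho_1(U)$ is discrete for every subgroup $U\subset\Gamma$ all of whose images $\rho_j(U)$ are unipotent.

\smallskip\noindent
By Lemma \ref{alg}, we may assume that all $\rho_j$ take values in $\PGL_2(K)$ for one number field $K\subset\C$. By Selberg's lemma, we may assume that $\Gamma$ is torsion-free. Condition (b) in the definition of a chain is now automatic.

We claim that {\it two non-trivial elements $a,b\in\Gamma$ are either transverse or commute.} If they are not transverse, then each $\rho_j(\langle a,b\rangle)$ is conjugate to a group of affine maps $z\mapsto\lambda z+\mu$. The commutator subgroup $U$ of $\langle a,b\rangle$ then acts by translations under every $\rho_j$. By $(*)$, the translations in $\rho_1(U)$ form a discrete subgroup of $\C$. Suppose that $U\ne1$. Then one of $\rho_1(a),\rho_1(b)$ has multiplier $\lambda\ne1$, and multiplication by $\lambda$ is an automorphism of this non-zero discrete subgroup. Hence $\lambda$ is a root of unity, and $a$ or $b$ has finite order. This contradiction proves the claim.

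Consider sequences in $\Gamma$ of the form $a_1\cdots a_l$, where $a_i$ runs through a fixed finitely generated abelian subgroup $A_i$. Call such an expression {\it reduced} if $A_1,\dots,A_l$ is a chain and each $a_i$ eventually leaves every finite subset of $A_i$. By Theorem \ref{height} and Northcott's theorem,

\smallskip
$(**)$ \ a reduced expression of length $l\ge1$ is never a constant sequence.

\smallskip\noindent
Along a subsequence, any expression of length $l$ equals a reduced expression of length at most $l$, multiplied on the right by a constant. To see this, apply the following two operations for as long as possible. A factor which is constant along a subsequence is moved to the right end, conjugating the factors that it passes. Two adjacent factors whose groups are not transverse are merged into one, which the claim allows. Each operation lowers the length, so the process stops.

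Next we show that an identity of sequences
\begin{equation}\label{ident}
b_1\cdots b_L=a_1\cdots a_l\,c,\qquad L>l,
\end{equation}
is impossible when both expressions are reduced and $c$ is constant. For $l=0$ this is $(**)$. Let $l\ge1$, and rewrite \eqref{ident} as
$$b_L^{-1}\cdots b_1^{-1}a_1\cdots a_l=c^{-1}.$$
If the groups of $b_1$ and $a_1$ are transverse, this contradicts $(**)$. Otherwise they generate an abelian group with the same fixed points, which contains $d=b_1^{-1}a_1$. If $d$ leaves every finite set, then $b_L^{-1}\cdots b_2^{-1}\,d\,a_2\cdots a_l$ is reduced, again contradicting $(**)$. So $d$ is constant along a subsequence, and there
$$b_2\cdots b_L=(da_2d^{-1})\cdots(da_ld^{-1})\,dc.$$
This is an identity of the form \eqref{ident} with $l-1$ in place of $l$. By induction, no such identity exists.

Finally, let $\Gamma=\langle\gamma_1\rangle\cdots\langle\gamma_r\rangle$, and choose transverse elements $x,y\in\Gamma$. The sequence $(x^ny^n)^r$, $n\ge1$, is a reduced expression of length $2r$. By (BG), it also has an expression of length $r$. Reducing the latter gives an identity \eqref{ident}, which is a contradiction.
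\end{proof}

To pass from unipotent subgroups to arithmeticity we use the following result. It is due to Selberg \cite{Se} for $k=\R$, and is proved for general products of $\SL_2$ by Benoist and Oh \cite{BO}.

\begin{theo}[Selberg, Benoist--Oh]\label{SBO}
Let $k=\R$ or $\Q_p$, and let $\Omega,\Omega'$ be lattices in the additive group $\R\times k$ whose projections to both factors are injective and dense. Suppose that the matrices
$$\begin{pmatrix}1&\omega\\0&1\end{pmatrix}\quad(\omega\in\Omega),\qquad\qquad\begin{pmatrix}1&0\\\omega'&1\end{pmatrix}\quad(\omega'\in\Omega')$$
generate a discrete subgroup of $\SL_2(\R)\times\SL_2(k)$. Then this subgroup is an arithmetic lattice of the form described in Theorem \ref{first}(2).
\end{theo}

\begin{proof}[Proof of Theorem \ref{first}]
The implication $(2)\Rightarrow(1)$ follows from \cite{MRS}. Assume (1). After passing to a subgroup of finite index, we may assume that $\Gamma$ is torsion-free, and so embeds discretely in $\PGL_2(\R)\times\PGL_2(k)$. Let $\rho_1,\rho_2$ be the two projections. We regard them as maps to $\PGL_2(\C)$, using $\R\subset\C$ and any field embedding $\Q_p\hookrightarrow\C$.

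We first show that both projections are injective. At least one image, say $\rho_j(\Gamma)$, is not virtually solvable. Theorem \ref{unip} with $s=1$ shows that it is not discrete in its factor. For a $p$-adic factor, this is because a non-trivial unipotent element generates a non-discrete subgroup.

Let $\Gamma'$ be the kernel of the other projection. Then $\rho_j(\Gamma')$ is discrete, torsion-free, and normal in $\rho_j(\Gamma)$. If $\Gamma'\ne1$, then $\rho_j(\Gamma')$ contains two transverse elements. Any element of $\rho_j(\Gamma)$ close enough to the identity centralizes both of them, and is therefore trivial. This would make $\rho_j(\Gamma)$ discrete. So $\Gamma'=1$. In particular the other image is not virtually solvable either, and the same argument shows that $\rho_j$ is injective.

Now apply Theorem \ref{unip} with $s=2$. The resulting subgroup $U$ fixes one rational point in each factor. In suitable coordinates it is a discrete subgroup $\Omega\subset\R\times k$. Both projections of $\Omega$ are injective, and the first has non-discrete, hence dense, image. We check that $\Omega$ is a lattice with dense second projection.

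If $k=\R$, then $\Omega$ is not cyclic, so it has rank two and is a lattice. Its second projection also has rank two, and is dense.

If $k=\Q_p$, put $\Omega_0=\Omega\cap(\R\times\Z_p)$. The first projection of $\Omega_0$ is discrete, since $\Z_p$ is compact. So $\Omega/\Omega_0$ is an infinite subgroup of $\Q_p/\Z_p$, and hence is all of it. As $\Omega$ is torsion-free, $\Omega_0\ne0$. Thus $\Omega_0$ is cocompact in $\R\times\Z_p$, and $\Omega$ is cocompact in $\R\times\Q_p$. Its second projection is unbounded, and hence dense.

Choose a conjugate $U'$ of $U$ in $\Gamma$ which is transverse to $U$. The fixed points of $U$ and $U'$ differ in both factors. After a conjugation in $\GL_2(\R)\times\GL_2(k)$, the squares of their elements are upper and lower unipotent matrices as in Theorem \ref{SBO}. So $\Gamma$ contains a lattice of the required form. Since $\Gamma$ is discrete, this lattice has finite index in it.
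\end{proof}

\begin{proof}[Proof of Corollary \ref{thin}]
Let $\Gamma\subset\SL_2(\cO)$ have (BG) and not be virtually solvable. In the real quadratic case, $\Gamma$ is a lattice in $\SL_2(\R)^2$ by Theorem \ref{first}, so it has finite index in $\SL_2(\cO)$.

In the cubic case, choose a non-real embedding $K\subset\C$ of the field and apply Theorem \ref{unip} with $s=1$. After a conjugation in $\GL_2(K)$, the group $U$ consists of the translations by a subgroup $\Omega$ of a fractional ideal, and $\Omega$ is not discrete in $\C$. The ratio of two $\Q$-independent elements of $K$ generates $K$, so it is not real. A free abelian subgroup of $K$ of rank at most two is therefore discrete, and $\Omega$ has rank three.

The same holds for a transverse conjugate of $U$. Hence some $\GL_2(K)$-conjugate of $\Gamma$ contains all upper and lower elementary matrices with off-diagonal entry in a non-zero ideal of $\cO$. Since $\cO^\times$ is infinite, these matrices generate a subgroup of finite index in $\SL_2(\cO)$, by Vaserstein's theorem \cite{Va,Li}. As $\GL_2(K)$ commensurates $\SL_2(\cO)$, the group $\Gamma$ has finite index.
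\end{proof}

\subsection{Big powers}

\begin{proof}[Proof of Theorem \ref{second}]
We may assume that $F$ is algebraically closed. Represent $g_i$ by $Y_iD_iY_i^{-1}$, where $D_i$ is either $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ or $\mathrm{diag}(\lambda_i,1)$ with $\lambda_i$ not a root of unity. The fixed points of $g_i$ are represented by columns of $Y_i$.

Let $R\subset F$ be the $\overline{\Q}$-algebra generated by the entries of the $Y_i^{\pm1}$, the $\lambda_i^{\pm1}$, and the elements $\det(\xi,\xi')^{-1}$, where $\xi$ and $\xi'$ are such columns for $g_i$ and $g_{i+1}$. Then $R$ is the coordinate ring of an irreducible variety $V$ over $\overline{\Q}$. Each $\lambda_i\notin\overline{\Q}$ is a non-constant function on $V$, so the condition $|\lambda_i|\ne1$ defines a dense open subset of $V(\C)$ in the complex topology. Since $V(\overline{\Q})$ is dense in $V(\C)$, some algebraic point satisfies all these conditions.

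Specializing at this point preserves infinite order and transversality of consecutive elements. It also preserves every relation among the $g_i$. So we may assume that $g_i\in\PGL_2(K)$ for a number field $K\subset\C$.

Take $\Gamma=\PGL_2(K)$ and $s=1$. The groups $\langle g_1\rangle,\dots,\langle g_l\rangle$ form a chain. By Theorem \ref{height}, the height of $g_1^{n_1}\cdots g_l^{n_l}$ tends to infinity with $\min_i|n_i|$, and the result follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{BP}]
If all solvable subgroups are abelian, then non-commuting elements have no common fixed point, and Theorem \ref{second} applies.

Conversely, let $a,b$ be non-commuting elements of a solvable subgroup. They have a common fixed point, so $\langle a,b\rangle$ is metabelian. Their fixed sets differ, so no non-trivial powers of $a$ and $b$ commute. Let $W$ be a non-trivial reduced word in the second derived subgroup of the free group of rank two. Then $W(a^n,b^n)=1$ for every $n$, which violates the big powers property.

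For the last assertion, the groups in question embed in $\PGL_2(\C)$ with no non-trivial unipotent elements; for the lattices, use the projection to any factor. Two elements with a common fixed point have unipotent commutator, so in these groups they commute. Hence every solvable subgroup is abelian.
\end{proof}

\end{document}
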